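# The sharp threshold for unconditional uniqueness for the periodic Benjamin–Ono equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $s\ge0$, we prove that the Benjamin–Ono equation is unconditionally well-posed in $H^s(\mathbb T)$ if and only if
$$s>s_*:=\frac{11-2\sqrt{30}}4=0.011387\ldots$$
In particular, distributional solutions in $C_tL^2$ are not unique, although the equation is globally well-posed in $L^2$.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, with normalized measure, and let $D=-i\partial_x$. The Benjamin–Ono equation is
$$\mathcal Lu+\partial_x(u^2)=0,\qquad \mathcal L:=\partial_t-\partial_x|D|=\partial_t-iD|D|.\tag{BO}$$
A *solution* is a real function $u\in C([0,T];L^2(\mathbb T))$ satisfying (BO) in the sense of distributions. Its spatial mean is constant.

Molinet [M] (see also [MP]) proved that every real datum in $H^s(\mathbb T)$, $s\ge0$, has a global solution in $C_tH^s$. This solution depends continuously on the datum and is smooth if the datum is. The flow even extends continuously to all $s>-1/2$ [GKT, KLV]. *Unconditional uniqueness* asks whether it is the only solution in $C([0,T];H^s)$.

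**Previous results.** Unconditional uniqueness on $\mathbb T$ was proved

- for $s\ge1/2$ by Molinet and Pilod [MP];
- for $s>1/6$ by Kishimoto [K3];
- for $s>3-\sqrt{33}/2\approx0.128$ by Moşincat and Pilod [MoP], who also treated the line.

Molinet and Zhu [MZ] have announced the range $s>1/10$ on the line. Moşincat and Pilod speculated that uniqueness holds "down to $L^2$, possibly missing the end-point". For KdV it does hold in $L^2$.

The non-uniqueness results of Christ [Ch], Gismondi–Ma–Pathak–Radu [GMPR] and Peng [P] for dispersive equations concern generalized solutions whose nonlinearity is not integrable. To our knowledge, no failure of uniqueness for (BO) was known in $C_tL^2$.

**Theorem 1.** *Let $T>0$.*

*(a) If $s>s_*$, two solutions in $C([0,T];H^s(\mathbb T))$ with the same initial datum coincide.*

*(b) Let $U_0,U_1$ be smooth solutions on $[0,T]$ with the same mean. There is a solution in $C([0,T];H^{s_*}(\mathbb T))$ that equals $U_0$ near $t=0$ and $U_1$ near $t=T$.*

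*(c) For any real $f,g\in L^2(\mathbb T)$ with the same mean, there is a solution in $C([0,T];L^2(\mathbb T))$ with $u(0)=f$ and $u(T)=g$.*

Thus every smooth datum, including zero, has infinitely many solutions in $C_tH^{s_*}$. This settles the periodic problem, endpoint included, and disproves the speculation of [MoP] on $\mathbb T$. We do not treat the line.

**Method.** Our approach shares some features with Kishimoto's work on periodic NLS [K1, K2]. There the nonlinearity of a rough solution is measured only in a weak norm, such as the $\ell^\infty$ bound on the Fourier coefficients of an $L^1$ function. Interactions are sorted by the value of the resonance function, and division by that function is iterated an unlimited number of times. Our uniqueness and non-uniqueness proofs also divide repeatedly by the resonance function, with $L^1_x$ as the weak norm.

The following heuristic explains the exponent. Two waves of frequency $N$ force a frequency $K\ll N$ resonantly only if one of them has modulation $\gtrsim KN$. A forcing of $L^1$ size $N^{-\gamma}$ produces such a wave with $L^2$ size $K^{-3/4}N^{1/4-\gamma}$. The resonant forcing at frequency $K$ is therefore at most
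$$\sum_N\min\big(N^{-2s},\,K^{-3/4}N^{1/4-s-\gamma}\big)\sim K^{-\Gamma(\gamma)},\qquad \Gamma(\gamma):=\frac{6s}{1+4s-4\gamma}.$$
For $s_*<s<1/4$, the map $\Gamma$ has no fixed point. Iterating it (§2) gives enough control to justify the Lax pair (§3). At $s=s_*$ a fixed point appears, and an infinite sequence of wave packets and normal form corrections realizes it (§§4–5).

In §§2–3 we also use Tao's gauge transform [T], modulation estimates in the spirit of [MV, MZ], a mollification argument as in [CET], and the algebra behind Gérard's explicit formula [G, GK]. The construction in §§4–5 is a convex integration scheme [DS]. It borrows moving intermittent blocks and temporal correctors from [BV, CL], and the use of one block at a time from [BCK].

## 2. The modulation bootstrap

In §§2–3, $u\in C([0,T];H^s)$ is a solution, and constants may depend on $u$ and on time cutoffs. By lowering $s$ we assume $s_*<s<1/4$. By the Galilean transformation $u(t,x+2\kappa t)-\kappa$ we assume that $u$ has mean zero. We write $L^pL^q=L^p_tL^q_x$.

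### Notation and gauge transform

The letters $K,M,N\ge1$ are dyadic. Let $P_N$ be smooth Littlewood–Paley projections to the *positive* frequencies $N/2<\xi<2N$. Put $u_N=P_Nu$, $u_+=\sum u_N$ and $u_-=\overline{u_+}$.

The *modulation* of a space-time frequency $(\tau,\xi)$ is $|\tau-\xi|\xi||$. Fix an even smooth function $0\le\eta\le1$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Let $Q_{\le\mu}$ have symbol $\eta((\tau-\xi|\xi|)/\mu)$, and put $Q_{>\mu}=1-Q_{\le\mu}$. These operators commute with complex conjugation and are uniformly bounded on $L^pL^2$.

If $\xi_0+\xi_1+\xi_2=0$, then
$$\Big|\sum\xi_j|\xi_j|\Big|=2|\xi|_{\min}|\xi|_{\rm med}\ge|\xi|_{\min}|\xi|_{\max}.\tag{2.1}$$

Let $\mathcal A$ be the algebra of bounded functions that are $\frac14$-Hölder in $t$ and $\frac12$-Hölder in $x$. Since $\|f\|_\infty^2\lesssim\|f\|_2\|f\|_{H^1}$,
$$L^\infty H^1\cap C^{1/2}_tL^2\subset\mathcal A.\tag{2.2}$$

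Put
$$F=\partial_x^{-1}u-\int_0^t\|u(t')\|_2^2\,dt',\qquad Z=e^{-iF}.$$
Then $F_t=|D|u-u^2$, so $F\in C_tH^1\cap C^1_tH^{-1}$. Multiplication $H^1\times H^{-1}\to H^{-1}$ is continuous, so mollification justifies the chain rule. It gives
$$DZ=-uZ,\qquad(\partial_t-iD^2)Z=2i(Du_-)Z.$$
Also $Z\in C_tH^1\cap C^1_tH^{-1}$, so $Z\in\mathcal A$ by interpolation and (2.2).

Define $w_N=-DP_NZ=P_N(uZ)$. Since $Z$ is $\frac12$-Hölder in $x$, the commutator $[P_N,Z]$ has norm $O(N^{-1/2})$ on $L^2$. Hence
$$\|u_N-\overline Zw_N\|_{L^\infty L^2}\lesssim N^{-1/2}.\tag{2.3}$$
Only positive frequencies of $Z$ contribute to $P_K((Du_-)Z)$. Therefore
$$\mathcal Lw_K=2iDP_K\sum_{M,N:\ M,K<4N}(D\overline{u_M})(D^{-1}w_N).\tag{2.4}$$
The sum converges absolutely in $L^\infty L^1$, with norm $\lesssim\sum_{M<4N}\frac MN(MN)^{-s}\lesssim1$.

An *$N$-wave* is a spatial translate of one of $u_N,w_N,\overline{u_N},\overline{w_N}$. Let $v$ be an $N$-wave and $\chi\in C_c^\infty(0,T)$. By (BO), (2.4) and Bernstein's inequality, $\|\mathcal L(\chi v)\|_{L^2L^2}\lesssim N^{3/2}$. Thus
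$$\|v\|_{L^\infty L^2}\lesssim N^{-s},\qquad\|Q_{>\mu}(\chi v)\|_{L^2L^2}\lesssim N^{3/2}/\mu.\tag{2.5}$$
We write $\tilde\chi$ for another time cutoff, equal to $1$ on $\operatorname{supp}\chi$.

For $0\le\gamma\le\frac12$, let $\mathrm H(\gamma)$ be the statement that, for every $\chi\in C_c^\infty(0,T)$,
$$\|Q_{>\mu}(\chi w_N)\|_{L^2L^2}\lesssim_\chi N^{1-\gamma}\mu^{-3/4}+N^{-1/2}\qquad(\mu\ge N\ge1).$$
This statement becomes stronger as $\gamma$ increases.

### Two estimates

**Lemma 2.** *If $\mu\gtrsim K$ and $\phi$ has Fourier support in $\{0<\xi\le2K,\ |\tau-\xi^2|\le\mu\}$, then $\|\phi\|_{L^2L^\infty}\lesssim\mu^{1/4}\|\phi\|_{L^2L^2}$.*

*Proof.* Choose a Schwartz function $\zeta\ge0$ with $\zeta\ge1$ on $[-1,1]$ and $\check\zeta$ compactly supported. The multiplier $\zeta((\tau-\xi^2)/\mu)\mathbf 1_{0<\xi\le2K}$ has kernel
$$\mu\check\zeta(\mu t)\sum_{0<\xi\le2K}e^{i(\xi x+\xi^2t)}.$$
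By van der Corput's second derivative test, the sum is $O(K|t|^{1/2}+|t|^{-1/2})$. This is $O(|t|^{-1/2})$ for $|t|\lesssim1/\mu$. So the kernel has $L^1L^\infty$ norm $O(\mu^{1/2})$, and the multiplier maps $L^2L^1$ to $L^2L^\infty$ with that norm. The $TT^*$ argument concludes the proof. ∎

Fix $c=10^{-3}$.

**Lemma 3.** *Assume $\mathrm H(\gamma)$. Let $v_j$ be an $N_j$-wave with $N_j\ge K/4$ for $j=1,2$, and put $N=\max(N_1,N_2)$. Let $\phi\in L^2L^2$ have frequencies $K/2\le|\xi|\le2K$ and modulation at most $cK^2$. Then*
$$\Big|\iint\chi a\,\phi\,v_1v_2\Big|\lesssim\|a\|_{\mathcal A}\|\phi\|_{L^2L^\infty}N^{-s}\big(K^{-1/2}+K^{-3/4}N^{1/4-\gamma}\big).$$

*Proof.* Normalize both norms to $1$. If $K<1/c$, Hölder's inequality suffices, so let $K\ge1/c$.

By (2.3), we may replace each $u$-factor by the corresponding $w$-factor and absorb a translate of $Z$ or $\overline Z$ into $a$. The error is
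$$\lesssim N_1^{-1/2}N_2^{-s}+N_2^{-1/2}N_1^{-s}\lesssim N^{-s}K^{-1/2}.$$
Next replace $v_j$ by $\tilde\chi v_j$. Then replace $\chi a$ by its image $a_K$ under the multiplier $\eta(\tau/cK^2)\eta(\xi/cK)$. Since $\|\chi a-a_K\|_\infty\lesssim K^{-1/2}$, the error is again $O(N^{-s}K^{-1/2})$.

The function $a_K\phi$ has frequencies $K/4\le|\xi|\le3K$ and modulation at most $8cK^2\le32cKN$. In particular, the integral vanishes unless $N_1\sim N_2$.

The quantity (2.1) is now at least $KN/16$, which exceeds $34cKN$. So the term in which both factors $\tilde\chi v_j$ carry $Q_{\le cKN}$ vanishes. In each remaining term, one factor carries $Q_{>cKN}$. By $\mathrm H(\gamma)$, its $L^2L^2$ norm is
$$\lesssim N^{1-\gamma}(KN)^{-3/4}+K^{-1/2}.$$
The other factor is $O(N^{-s})$ in $L^\infty L^2$. Hölder's inequality finishes the proof. ∎

### The iteration

**Proposition 4.** *$\mathrm H(0)$ holds. If $0\le\gamma<\frac14-s$, then $\mathrm H(\gamma)$ implies $\mathrm H(\min\{\Gamma(\gamma),\frac12\})$.*

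*Proof.* Fix $\mu\ge K$. By (2.5), the part of $\chi w_K$ with modulation above $cK^2$ is $O(K^{-1/2})$ in $L^2L^2$. It remains to test $\chi w_K$ against a function $g$ of unit $L^2L^2$ norm, with frequencies $K/2\le\xi\le2K$ and modulation in $[\mu/2,cK^2]$.

Put $g_1=(\mathcal L^*)^{-1}g$ and $\phi=\overline{DP_Kg_1}$. A dyadic decomposition in modulation and Lemma 2 give
$$X:=\|\phi\|_{L^2L^\infty}\lesssim K\mu^{-3/4}.$$
Since $\langle\chi w_K,g\rangle=\langle\mathcal L(\chi w_K),g_1\rangle$, equation (2.4) yields
$$|\langle\chi w_K,g\rangle|\lesssim\mu^{-1}+\sum_{M,K<4N}\Big|\iint\chi\phi\,(D\overline{u_M})(D^{-1}w_N)\Big|.\tag{2.6}$$
The sum is $O(X)$, which proves $\mathrm H(0)$.

Now assume $\mathrm H(\gamma)$. On the relevant frequency supports, $M^{-1}D$ and $ND^{-1}$ are convolutions with kernels bounded in $L^1$. Each term of the sum is thus bounded by an average of expressions
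$$\frac MN\Big|\iint\chi\phi\,v_1v_2\Big|,$$
where $v_1$ is a translate of $\overline{u_M}$ and $v_2$ is a translate of $w_N$.

*Terms with $M<K$.* Here $N\sim K$, and (2.1) is at least $KM/2$. Split $\tilde\chi v_1$ and $\chi v_2$ at modulation $KM/8$. By (2.5), the terms with a high-modulation factor contribute
$$\lesssim\frac MK\,X\,\frac{K^{3/2}}{KM}\,M^{-s}=XK^{-1/2}M^{-s}.$$
If both factors have low modulation, only the part of $\phi$ with modulation at least $KM/4$ contributes. That part is $O(1/M)$ in $L^2L^2$. Bernstein's inequality for the first factor bounds this contribution by $\frac MK\cdot\frac1M\cdot M^{1/2}$. Summing over $M<K$ gives $O(XK^{-1/2}+K^{-1/2})$.

*Terms with $M\ge K$.* Here $N\sim M$ and $N\ge K/4$. By Hölder's inequality and Lemma 3, their sum is
$$\lesssim X\sum_{N\ge K/4}\Big(N^{-s}K^{-1/2}+\min\big\{N^{-2s},K^{-3/4}N^{1/4-s-\gamma}\big\}\Big)\lesssim X\big(K^{-1/2}+K^{-\Gamma(\gamma)}\big).$$
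Indeed, the first entry of the minimum decreases geometrically, the second increases geometrically, and they agree at $N=K^{3/(1+4s-4\gamma)}$.

Inserting these bounds in (2.6) proves the claim. ∎

The inequality $\Gamma(\gamma)>\gamma$ on $[0,\frac14-s]$ is equivalent to
$$4\gamma^2-(1+4s)\gamma+6s>0.$$
The discriminant is $16s^2-88s+1$, which is negative because $s_*<s<\frac14$. By Proposition 4 and the continuity of $\Gamma$, the supremum of the $\gamma$ for which $\mathrm H(\gamma)$ holds cannot be less than $\frac14-s$. Since $\Gamma(\frac14-s)=\frac34$, one more application shows that **$\mathrm H(\frac12)$ holds**.

**Corollary 5.** *If $v_j$ is an $N_j$-wave for $j=0,1,2$, then*
$$\Big|\iint\chi a\,v_0v_1v_2\Big|\lesssim\|a\|_{\mathcal A}\,(\max_jN_j)^{-s}.$$

*Proof.* Let $K=N_0$ be the smallest frequency. Write $\tilde\chi v_0=\phi+\phi'$ with $\phi=Q_{\le cK^2}(\tilde\chi v_0)$. Bernstein's inequality and (2.5) give $\|\phi\|_{L^2L^\infty}\lesssim K^{1/2}$ and $\|\phi'\|_{L^2L^\infty}\lesssim1$. Use Lemma 3 with $\gamma=\frac12$ for $\phi$, and Hölder's inequality for $\phi'$. ∎

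## 3. Proof of Theorem 1(a)

Let $J=\eta(D/\Lambda)$, $v=Ju$ and $R=J(u^2)-v^2$. Then
$$v_t=\partial_x(|D|v-v^2)-R_x.$$
As $\Lambda\to\infty$, we have $v\to u$ in $C_tL^2$ and $R\to0$ in $C_tL^1$. Moreover,
$$\sup_{\|a\|_{\mathcal A}\le1}\Big|\iint\chi a\,R\,v_\pm\Big|\longrightarrow0.\tag{3.1}$$
To see this, expand all three copies of $u$ dyadically. Since $J$ is convolution with a kernel bounded in $L^1$, Corollary 5 bounds each term by $C(\max N_j)^{-s}$. This is summable over dyadic triples. Each fixed term vanishes for large $\Lambda$, because then $J(v_1v_2)=Jv_1\,Jv_2$.

### The Lax operator

Let $\Pi$ be the projection onto $L^2_+$, the space of functions with frequencies $\xi\ge0$. For real $f\in L^2$, put $T_fh=\Pi(fh)$ and $L_f=D-T_f$. We recall some facts from [GK].

We have $\|T_fh\|_2\lesssim\|f\|_2\|h\|_2^{1/2}\|h\|_{H^1}^{1/2}$. So $L_f$ is self-adjoint on $H^1\cap L^2_+$, is bounded below, and has a compact resolvent that is norm continuous in $f\in L^2$.

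The shift $Sh=e^{ix}h$ is an isometry with range of codimension one, and $S^*L_fS=L_f+1$. By min–max, the eigenvalues satisfy $\lambda_{n+1}\ge\lambda_n+1$. Let $\pi_n$ be the rank-one spectral projections. For $\mathbf n=(n_0,\dots,n_k)$, put
$$\Phi_{\mathbf n}(f)=\langle\pi_{n_0}S^*\pi_{n_1}S^*\cdots S^*\pi_{n_k}1,1\rangle.$$
Since $L_f1=-\Pi f$, for $k\ge0$ we have the iterated sum
$$\hat f(k)=-\langle S^{*k}L_f1,1\rangle=-\sum_{n_0}\cdots\sum_{n_k}\lambda_{n_k}(f)\,\Phi_{\mathbf n}(f).\tag{3.2}$$
It therefore suffices to prove, in $\mathcal D'(0,T)$, that
$$\frac d{dt}\lambda_n(u)=0,\qquad\frac d{dt}\Phi_{\mathbf n}(u)=i\sum_{j<k}\big(2\lambda_{n_j}(u)+1\big)\Phi_{\mathbf n}(u).\tag{3.3}$$
These functions are continuous on $[0,T]$, so (3.3) and (3.2) determine $u(t)$ from $u(0)$.

Define $P$ by its matrix in the basis $(e^{ijx})_{j\ge0}$:
$$P_{jk}=i\big(j^2\delta_{jk}-2\min(j,k)\,\hat v(j-k)\big).$$
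It preserves smooth functions, is skew-symmetric, and satisfies
$$P1=0,\qquad[S^*,P]=i(2L_v+1)S^*,\qquad[P,L_v]=-T_{\partial_x(|D|v-v^2)}.\tag{3.4}$$
The first two identities are read off from the entries. For the third, the part of $[P,L_v]_{jk}$ linear in $v$ is $-i(j-k)|j-k|\hat v(j-k)$. The quadratic part is
$$2i\sum_{l\in\mathbb Z}\big(\min(j,l)-\min(l,k)\big)\hat v(j-l)\hat v(l-k)=i(j-k)\widehat{v^2}(j-k),$$
by symmetrization under $l\mapsto j+k-l$.

With $G_z=(L_v-z)^{-1}$, it follows that
$$\partial_tL_v=[P,L_v]+T_{R_x},\qquad\partial_tG_z=[P,G_z]-G_zT_{R_x}G_z.\tag{3.5}$$

### Removing the mollification

Fix $t_0\in(0,T)$ and finitely many indices $n$. Let $\mathcal C_n$ be the circle of radius $\frac12$ about $\lambda_n(u(t_0))$. For $t$ in a small open interval $I\ni t_0$ and for large $\Lambda$, this circle encloses only $\lambda_n(v(t))$ and stays at distance at least $\frac14$ from the spectrum. All bounds below are uniform in $\Lambda$ and in $z\in\bigcup\mathcal C_n$.

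Call a family $f=f_\Lambda:I\to C^\infty\cap L^2_+$ *admissible* if it is bounded in $\mathcal B:=L^\infty H^1\cap C_t^{1/2}L^2$ and $L_vf$ is bounded in $L^\infty L^\infty$.

*If a family $h$ of such functions is bounded in $\mathcal B$, then $G_zh$ is admissible.* Indeed, $G_z$ is bounded from $L^2$ to $H^1$ and, by duality, from $H^{-1}$ to $L^2$. The function $v$ is bounded in $L^2$ and Lipschitz in $H^{-2}$, so $\|v(t)-v(t')\|_{H^{-1}}\lesssim|t-t'|^{1/2}$. Hence
$$G_z(t)-G_z(t')=G_z(t)\,T_{v(t)-v(t')}\,G_z(t')$$
has norm $O(|t-t'|^{1/2})$ on $L^2$. Finally, $L_vG_zh=h+zG_zh$ is bounded.

*If $f,g$ are admissible and $\chi\in C_c^\infty(I)$, then*
$$\int\chi\,\langle T_{R_x}f,g\rangle\,dt=-\iint\chi R\,\partial_x(f\bar g)\longrightarrow0.\tag{3.6}$$
To prove this, write $Df=v_+f+\Pi(v_-f)+L_vf$. Since $s>0$,
$$\|\Pi(v_-f)\|_\infty\le\sum_{k\ge1}|\hat f(k)|\sum_{j=1}^k|\hat v(j)|\lesssim\sum_{k\ge1}k^{1/2-s}|\hat f(k)|\lesssim\|f\|_{H^1}.$$
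The same applies to $g$. Thus $D(f\bar g)=(v_+-v_-)f\bar g+O_{L^\infty}(1)$, and $f\bar g$ is bounded in $\mathcal A$ by (2.2). Now (3.6) follows from (3.1) and from $R\to0$ in $C_tL^1$.

We now prove (3.3). Write $\pi_n=-\frac1{2\pi i}\oint_{\mathcal C_n}G_z\,dz$. Choose a fixed smooth $h$ with $\pi_n(u(t_0))h\ne0$, and put $f=\pi_n(v)h$. After shrinking $I$, both $f$ and $f/\|f\|_2^2$ are admissible. By (3.5),
$$\frac d{dt}\lambda_n(v)=\big\langle T_{R_x}f,\ f/\|f\|_2^2\big\rangle.$$
Letting $\Lambda\to\infty$ and using (3.6) gives the first equation in (3.3) on $I$.

Next differentiate $\Phi_{\mathbf n}(v)=\langle Y1,1\rangle$, where $Y=\pi_{n_0}S^*\cdots S^*\pi_{n_k}$. By (3.4), the commutator terms from (3.5) add up to
$$\langle[P,Y]1,1\rangle+i\sum_{j<k}\big(2\lambda_{n_j}(v)+1\big)\Phi_{\mathbf n}(v).$$
The first term is zero because $P1=0$ and $P$ is skew-symmetric. The remaining terms of the derivative are contour integrals of $\langle T_{R_x}f,g\rangle$, with
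$$f=G_{z_j}S^*\cdots S^*G_{z_k}1,\qquad g=G_{\bar z_j}S\cdots SG_{\bar z_0}1.$$
These are admissible, since $S$ and $S^*$ are bounded on $\mathcal B$. By (3.6), the terms vanish in the limit. This proves (3.3) near the arbitrary time $t_0$, and with it Theorem 1(a). ∎

## 4. The iteration step

The notation of this section is independent of §§2–3. For $\partial^\alpha=\partial_t^{\alpha_0}\partial_x^{\alpha_1}$, write $|\alpha|=\alpha_0+\alpha_1$ and $[\alpha]=2\alpha_0+\alpha_1$.

Let $I\subset(0,T)$ be a compact interval. A pair $(u,\rho)$ of smooth real functions on $[0,T]\times\mathbb T$ is a *$(K,\delta,I)$-subsolution* if

- **(S1)** $\mathcal Lu+\partial_x(u^2+\rho)=0$, and $\rho_x=0$ for $t\notin I$;
- **(S2)** $\rho\ge\delta$, and $\int\rho\,dx\le4\delta$ for all $t$;
- **(S3)** $|\partial^\alpha\rho|\le K^{[\alpha]}\rho$ and $|\partial^\alpha u|\le K^{1+[\alpha]}$ for $|\alpha|\le5$.

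**Proposition 6.** *There are absolute constants $C_1\in\mathbb N$ and $K_*$ with the following property. Let $K\ge K_*$ and $N$ be integers, and suppose*
$$K^{5.7}\le N\le K^6,\qquad K^{-1}\le\delta\le\log K.$$
*Let $(u,\rho)$ be a $(K,\delta,I)$-subsolution, and suppose the closed $4K^{-2}$-neighbourhood $I'$ of $I$ lies in $(0,T)$. Then there is a $(C_1N,\delta',I')$-subsolution $(u',\rho')$, with $u'=u$ for $t\notin I'$, such that*
$$\delta'=C_1\delta^{1/2}K^{3/4}N^{-1/4},\qquad\|u'-u\|_{C_tH^s}\lesssim\delta^{1/2}N^s\quad(0\le s\le1).$$

We cancel $\rho$ by the time average of the square of a narrow wave packet moving at the group velocity. A square can cancel only a nonnegative function, so the new error $\rho'$ must again be positive. We ensure this by adding a nonnegative envelope $e$ that travels with the packet.

*Proof.* Put
$$r=(K/N)^{1/2},\qquad H=(K\delta/r)^{1/2},\qquad\varepsilon=rH=\delta^{1/2}K^{3/4}N^{-1/4}.$$
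For large $K$, the hypotheses give
$$r\le K^{-2},\qquad K^{-5/4}\le\varepsilon\le1,\qquad\varepsilon\le K^{-1/6}\delta,\qquad\delta\Big(\frac{K^5}N+\frac1K\Big)\log K\le\varepsilon.\tag{4.1}$$
The last inequality uses $K^{17/4}N^{-3/4}\le K^{-1/40}$.

We will choose a constant $C_0\ge1$, then $C_1$, then $K_*$. Implicit constants are independent of all three.

Write $f=\mathcal O(M)$ if $|\partial^\alpha f|\lesssim N^{[\alpha]}M$ for $|\alpha|\le5$. Call $f$ *slow of size $M$* if, pointwise,
$$|\partial^{\alpha+\beta}f|\lesssim N^{[\alpha]}K^{[\beta]}M\qquad(|\alpha|,|\beta|\le5).$$
Both notions are multiplicative.

**Step 1: cells and profiles.** By (S3), $\rho$ varies by a bounded factor on rectangles of size $O(K^{-2})\times O(K^{-1})$. With (S2), this gives $\rho\lesssim K\delta$.

Let $\tilde\rho$ be the convolution of $\rho$ with a standard nonnegative mollifier supported in $|t|\le N^{-2}$, $|x|\le N^{-1}$. We need it only within $3K^{-2}$ of $I$. It satisfies $\tilde\rho\sim\rho$, it is slow of size $\rho$, and
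$$\rho-\tilde\rho=\mathcal O(\delta K^2/N)=\mathcal O(\varepsilon).\tag{4.2}$$
For $\alpha=0$ this is the mean value theorem. For $\alpha\ne0$, apply (S3) to each term separately.

Choose $\psi\in C_c^\infty(-1,1)$ with $\sum_{p\in\mathbb Z}\psi(\cdot-p)^2=1$. Choose $\tilde\psi\in C_c^\infty(-2,2)$ with values in $[0,1]$, equal to $1$ on $[-1,1]$. A *cell* is a pair $\nu=(p,l)$ with $p\in\mathbb Z$, $\operatorname{dist}(p/K^2,I)\le K^{-2}$ and $l\in\mathbb Z/K\mathbb Z$. Put
$$\chi_\nu=\psi(K^2t-p)\,\psi(Kx/2\pi-l),\qquad\rho_\nu=\rho(p/K^2,2\pi l/K),$$
with $\chi_\nu$ periodized in $x$. Define $\tilde\chi_\nu$ in the same way from $\tilde\psi$. The function $\kappa=\sum_\nu\chi_\nu^2$ depends only on $t$ and equals $1$ on $I$.

For each $p$ we have $\sum_l\rho_{(p,l)}\sim K\delta$. Divide an auxiliary circle $\mathbb T$ into four equal arcs. For each $p$, subdivide arc number $p\bmod4$ into arcs $J_{(p,l)}$ with lengths proportional to $\rho_{(p,l)}$. Then
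$$|J_\nu|\sim\frac{\rho_\nu}{K\delta}\gtrsim\frac1K.\tag{4.3}$$

Fix a nonzero real $g\in C_c^\infty(\frac13,\frac23)$. Fix $\tilde g\in C_c^\infty(0,1)$ with values in $[0,1]$, equal to $1$ on $[\frac13,\frac23]$. Transplant them affinely from $[0,1]$ to $J_\nu$. This gives periodic functions $g_\nu$ and $\tilde g_\nu$, where we normalize the first so that $\int_{\mathbb T}g_\nu^2=1$. Define $\phi$ and $\tilde\phi$ in the same way from the arc $[0,r]$.

By construction, for any $t$ and any $y\in\mathbb T$, at most one of the functions $\tilde\chi_\nu(t,\cdot)\tilde g_\nu(y)$ is nonzero.

**Step 2: envelope and packet.** Introduce the phases
$$y=K^4t,\qquad z=K(x+2Nt),\qquad\theta=Nx+N^2t.$$
Define
$$h=\sum_\nu\tilde\chi_\nu\,\tilde g_\nu(y)\,\tilde\phi(z),\qquad e=C_0KH\,h^2,\qquad e_0=C_0KH\sum_\nu\tilde\chi_\nu^2\int\tilde g_\nu^2\int\tilde\phi^2.$$
At each time, $h$ is supported in a set of measure $O(r/K)$. Hence
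$$\int e\,dx\lesssim C_0\varepsilon.\tag{4.4}$$
By (4.3), $e_0$ is slow of size $C_0(\varepsilon/\delta)\rho$. By (4.1), $C_0\varepsilon/\delta$ is as small as we wish once $K_*$ is large. So $a=(\tilde\rho-e_0)^{1/2}$ is well defined and slow of size $\rho^{1/2}$. Put
$$B=a\sum_\nu\chi_\nu g_\nu(y),\qquad A=B\,\phi(z),\qquad W=\frac{\sqrt2}NA\sin\theta,\qquad w=W_x.$$
Note that $h=1$ on $\operatorname{supp}A$.

By (4.3), for $0\le n\le5$,
$$\partial_x^nB=\mathcal O\big(K^n(K\delta)^{1/2}\big),\qquad B_t=\mathcal O\big(K^5(K\delta)^{1/2}\big).\tag{4.5}$$
We have $K/r=Nr=(NK)^{1/2}$ and $(\partial_t-2N\partial_x)z=0$. Therefore
$$\partial_x^nA=\mathcal O\big((Nr)^nH\big),\qquad A_t-2NA_x+iA_{xx}=\mathcal O(NKH).\tag{4.6}$$
In particular $w=\sqrt2A\cos\theta+\mathcal O(rH)$, and so
$$w=\mathcal O(H),\qquad w^2=A^2(1+\cos2\theta)+\mathcal O(\varepsilon H).\tag{4.7}$$

Write $\mathcal L=\partial_t+i\partial_x^2+2iD^2\Pi_{<0}$, where $\Pi_{<0}$ projects onto negative frequencies. Then
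$$(\partial_t+i\partial_x^2)(Ae^{i\theta})=(A_t-2NA_x+iA_{xx})e^{i\theta}.$$
By (4.6) and the support bound, $|\hat A(t,\xi)|\lesssim|\xi|^{-5}(Nr)^5\varepsilon/K$. Thus
$$N^{-1}\big|D^2\Pi_{<0}(Ae^{i\theta})\big|\le N^{-1}\sum_{|\xi|>N}\xi^2|\hat A(t,\xi)|\lesssim Kr\varepsilon\le\varepsilon.$$
Applying $N^{-[\alpha]}\partial^\alpha$ to $Ae^{i\theta}$ only replaces $A$ by an amplitude with the same Fourier bound. We conclude that
$$\mathcal LW=Y+\mathcal O(\varepsilon),\qquad Y=\mathcal O(KH),\qquad\operatorname{supp}Y\subset\operatorname{supp}A.\tag{4.8}$$

**Step 3: the normal form correction.** Put
$$\sigma=A^2(1+\cos2\theta)+e-\kappa a^2-e_0.$$
We construct a smooth real $V$, vanishing for $t\notin I'$, such that
$$\mathcal LV=-\sigma+\mathcal O(\varepsilon),\qquad v:=V_x=\mathcal O(\delta K^{-2}\log K).\tag{4.9}$$

By Step 1, the squares $A^2$ and $h^2$ contain no cross terms between cells. Expand $\sigma$ in Fourier series in $z$ and $\theta$. In the term independent of $z$ and $\theta$, expand also in $y$. The constant term of that expansion is cancelled exactly by $\kappa a^2+e_0$. Hence
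$$\sigma=\sum_{\substack{k\in\mathbb Z,\ m\in\{0,\pm2\}\\(k,m)\ne(0,0)}}b_{km}\,e^{i(kz+m\theta)}+\sum_{j\ne0}b_j\,e^{ijy},$$
where
$$b_{k,\pm2}=\tfrac12\widehat{\phi^2}(k)B^2,\qquad b_{k0}=\widehat{\phi^2}(k)B^2+C_0KH\,\widehat{\tilde\phi^2}(k)\sum_\nu\tilde\chi_\nu^2\,\tilde g_\nu(K^4t)^2,$$
$$b_j=\sum_\nu\Big(a^2\chi_\nu^2\,\widehat{g_\nu^2}(j)+C_0KH\,\widehat{\tilde\phi^2}(0)\,\tilde\chi_\nu^2\,\widehat{\tilde g_\nu^2}(j)\Big).$$

Give $b_{km}$ the weight $\omega=\langle rk\rangle^{-20}$ and $b_j$ the weight $\omega=\langle j/K\rangle^{-20}$. We have $|\widehat{\phi^2}(k)|\lesssim\omega$, $|\widehat{\tilde\phi^2}(k)|\lesssim r\omega$ and $C_0KHr\le K\delta$. At each time, $b_{km}$ is supported in an interval of length $O(1/K)$. By (4.3), $b_j$ is slow of size $\omega\rho$.

Together with (4.5) and (S2), these facts show that every coefficient $b$ satisfies
$$\|\partial^\alpha\partial_x^nb\|_{L^\infty L^\infty}+K\|\partial^\alpha\partial_x^nb\|_{L^\infty L^1}\lesssim N^{[\alpha]}K^{1+n}\delta\omega\qquad(|\alpha|,n\le5).\tag{4.10}$$
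In addition, $\partial_tb_{km}=\mathcal O(K^6\delta\omega)$ and $\partial_tb_j=\mathcal O(K^3\delta\omega)$.

The modes with $|k|>N/K$ or $|j|>K^2$ add up to $\mathcal O(K\delta r^{18}+\delta K^{-17})=\mathcal O(\varepsilon)$. Write each remaining mode as $be^{i(\tau_0t+\xi_0x)}$. Its exponential factor is $\mathcal O(1)$. Its resonance function $\Omega=\tau_0-\xi_0|\xi_0|$ equals

- $kK(2N-|k|K)$ if $m=0$;
- $\mp\big(N^2+(N\pm kK)^2\big)$ if $m=\pm2$;
- $jK^4$ for the $j$-modes.

Summing over these remaining modes, define
$$V=-\sum\frac b{i\Omega}\,e^{i(\tau_0t+\xi_0x)}.$$
It is real, since the modes occur in conjugate pairs.

By (4.10), $|\widehat{\partial^\alpha b}(t,\xi)|\lesssim N^{[\alpha]}\delta\omega\langle\xi/K\rangle^{-5}$. Also,
$$\big|(\xi_0+\xi)|\xi_0+\xi|-\xi_0|\xi_0|\big|\le2|\xi|\,(|\xi_0|+|\xi|).$$
Summing over $\xi$, we obtain
$$\mathcal L\big(be^{i(\tau_0t+\xi_0x)}\big)=\Big(i\Omega b+b_t+\mathcal O\big(\delta\omega K^2(|\xi_0|+K)\big)\Big)e^{i(\tau_0t+\xi_0x)}.$$
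The contribution of one mode to $v$ is $\mathcal O\big(K\delta\omega(|\xi_0|+K)/|\Omega|\big)$. Using $\sum_k\omega\lesssim1/r$ and $K/N=r^2$, we get the following totals in the $\mathcal O$ sense.

| Modes | $\lvert\xi_0\rvert+K$ | Lower bound for $\lvert\Omega\rvert$ | Contribution to $\mathcal LV+\sigma$ | Contribution to $v$ |
|---|---|---|---|---|
| $m=0$, $k\ne0$ | $\sim\lvert k\rvert K$ | $\lvert k\rvert KN$ | $\delta K^5N^{-1}\log K+\delta Kr$ | $\delta r$ |
| $m=\pm2$ | $\sim N$ | $N^2$ | $\delta Kr$ | $\delta r$ |
| $j\ne0$ | $K$ | $\lvert j\rvert K^4$ | $\delta K^{-1}\log K$ | $\delta K^{-2}\log K$ |

By (4.1), this proves (4.9).

**Step 4: the new subsolution.** Put $\delta'=C_1\varepsilon$ and
$$u'=u+w+v,\qquad\rho'=2\delta'+\kappa\rho+u^2-(u')^2-\mathcal LW-\mathcal LV.$$
Since $(1-\kappa)\rho$ is independent of $x$, the equation in (S1) holds. For $t\notin I'$ we have $u'=u$ and $\rho'=2\delta'$.

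By (4.8) and (4.9), $\rho'=2\delta'+e+E_1+E_2$, where
$$E_1=A^2(1+\cos2\theta)-w^2-2(u+v)w-Y,$$
$$E_2=\kappa(\rho-\tilde\rho)-(1-\kappa)e_0-v(2u+v)+\mathcal O(\varepsilon).$$

Since $u=\mathcal O(K)$, the bounds (4.7)–(4.9) give $E_1=\mathcal O(KH)$. Moreover, $E_1$ is supported in $\operatorname{supp}A$, where $e=C_0KH$. Fix $C_0$ so large that $|E_1|\le e/2$.

For $t\notin I$, the function $\rho$ is constant in $x$, so $\rho\le4\delta$ there. Hence $(1-\kappa)e_0=\mathcal O(C_0\varepsilon)$. With (4.1), (4.2) and (4.9), this gives $E_2=\mathcal O(C_0\varepsilon)$.

By (4.4), for large $C_1$ we have $|E_2|\le\delta'$ and $\frac32\int e\,dx\le\delta'$. Then
$$\rho'\ge\delta'+e/2,\qquad\int\rho'\,dx\le4\delta',$$
which gives (S2).

For $1\le|\alpha|\le5$ we have $|\partial^\alpha h|\lesssim rN^{[\alpha]}$. Also $C_0KHr^2=C_0Kr\varepsilon\le\varepsilon$ for large $K$. So $\sqrt e=(C_0KH)^{1/2}h$ satisfies $|\partial^\alpha\sqrt e|\lesssim N^{[\alpha]}\sqrt\varepsilon$, and therefore $|\partial^\alpha e|\lesssim N^{[\alpha]}(e+\varepsilon)$. It follows that
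$$|\partial^\alpha\rho'|\lesssim C_0N^{[\alpha]}(e+\varepsilon)\lesssim C_0N^{[\alpha]}\rho'.$$
Moreover $u'=\mathcal O(K+H)=\mathcal O(N)$. Thus (S3) holds with parameter $C_1N$ once $C_1$ is large enough.

Finally, the support bound gives
$$\|w\|_2+N^{-1}\|w_x\|_2\lesssim H(r/K)^{1/2}=\delta^{1/2}.$$
By (4.9), $v$ obeys the same bound. Interpolation gives the $H^s$ estimate. ∎

## 5. Proof of Theorem 1(b) and (c)

**The initial subsolution.** Let $d=U_1-U_0$, which has mean zero. We may assume $d\not\equiv0$. Choose a smooth $\chi(t)\in[0,1]$ that equals $0$ for $t\le T/3$ and $1$ for $t\ge2T/3$, with $|\chi'|\lesssim1/T$. Put
$$\delta_0=\|d\|_{C_tL^2}^2+\|\chi'\partial_x^{-1}d\|_\infty,\qquad u_0=U_0+\chi d,$$
$$\rho_0=2\delta_0+\chi(1-\chi)d^2-\chi'\partial_x^{-1}d.$$
The identity $(1-\chi)U_0^2+\chi U_1^2=u_0^2+\chi(1-\chi)d^2$ gives (S1) with $I_0=[T/3,2T/3]$. Condition (S2) is immediate, and (S3) holds for all large $K$.

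**The frequencies.** The polynomial
$$2s_*X^2-\big(s_*+\tfrac14\big)X+\tfrac34$$
has discriminant $(16s_*^2-88s_*+1)/16=0$. Its double root is
$$b=3+\tfrac12\sqrt{30}=5.738\ldots\in(5.7,6).$$
For a large number $\beta$ and $q\ge0$, put
$$K_q=C_1\big\lceil\exp(\beta b^q-q)\big\rceil,\qquad N_q=K_{q+1}/C_1,\qquad\delta_{q+1}=C_1\delta_q^{1/2}K_q^{3/4}N_q^{-1/4}.$$
If $\beta$ is large enough, then:

- $K_q\ge K_*$ and $K_q^{5.7}\le N_q\le K_q^6$ for all $q$;
- $\sum_q4K_q^{-2}<T/6$;
- $K_0^{-1}\le\delta_0\le\log K_0$, and $(u_0,\rho_0)$ is a $(K_0,\delta_0,I_0)$-subsolution.

By (4.1) and induction, $K_{q+1}^{-1}\le\delta_{q+1}\le\delta_q/4$ for large $\beta$. So Proposition 6 applies at every stage. It produces subsolutions $(u_q,\rho_q)$ with $u_q=u_0$ outside $[T/6,5T/6]$.

**Convergence at the endpoint.** Put $x_q=\log(\delta_qN_q^{2s_*})$. With $O(1)$ uniform in $q$,
$$\begin{aligned}x_{q+1}-\tfrac12x_q&=2s_*\log K_{q+2}-\big(s_*+\tfrac14\big)\log K_{q+1}+\tfrac34\log K_q+O(1)\\&=-\big(s_*+\tfrac12\big)q+O(1).\end{aligned}$$
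The terms containing $\beta b^q$ cancel by the choice of $b$. By induction, $x_q\le C-q$ for some $C$. Hence
$$\sum_q\|u_{q+1}-u_q\|_{C_tH^{s_*}}\lesssim\sum_qe^{x_q/2}<\infty.$$
So $u_q$ converges in $C_tH^{s_*}$ to some $u$. In $C_tL^1$ we have $u_q^2\to u^2$ and $\rho_q\to0$, so $u$ solves (BO). It equals $U_0$ near $t=0$ and $U_1$ near $t=T$. This proves (b).

Since $\sum_q\delta_q^{1/2}\le2\delta_0^{1/2}$, we also have, with an absolute constant,
$$\|u-U_0\|_{C_tL^2}\lesssim\|d\|_{C_tL^2}+\big(\|d\|_{C_tL^2}/T\big)^{1/2}.\tag{5.1}$$

**Proof of (c).** Let $U$ be Molinet's solution with datum $f$. Let $U^{(1)}$ be the constant solution equal to the mean of $f$. By continuous dependence, for $n\ge2$ there are smooth solutions $U^{(n)}$ with the same mean and $\|U^{(n)}-U\|_{C([0,T];L^2)}\le4^{-n}$.

For each $n\ge1$, use (b) on the interval $[2^{-n-1}T,2^{-n}T]$ to join $U^{(n+1)}$ to $U^{(n)}$. The pieces agree with a single smooth solution near each junction, so they form a solution $u$ on $(0,T/2]$. By (5.1), $\|u(t)-U(t)\|_2\lesssim2^{-n/2}$ on the $n$-th interval. Thus $u$ extends continuously in $L^2$ to $t=0$, with $u(0)=f$. Near $t=T/2$ it is constant and equal to the mean of $f$.

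Apply the same construction to $g(-x)$, and use the symmetry $(t,x)\mapsto(T-t,-x)$ of (BO). This gives a solution on $[T/2,T]$ that starts from the same constant and ends at $g$. Joining the two solutions proves (c). ∎
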